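\documentclass[12pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Thom's gradient conjecture for the gradient method in o-minimal structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Thom's gradient conjecture holds in discrete time, both at a point and at infinity. If the gradient method is applied to a function definable in an o-minimal structure, whose gradient is $L$-Lipschitz, with variable step sizes at most $\bar\alpha<1/L$, then the radial projection of the iterates has finite length. The iterates thus approach their limit, or escape to infinity, along a single direction. At a point, the threshold $1/L$ cannot be increased. The proof rests on a uniform Kurdyka-\L{}ojasiewicz inequality in two variables. This inequality also bounds the length of bounded trajectories of time-dependent definable gradient systems, uniformly in the viscosity.
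\end{abstract}

\noindent\textbf{Keywords:} gradient conjecture, directional convergence, Kurdyka-\L{}ojasiewicz inequality, vanishing viscosity.

\section{Introduction}
\label{sec:intro}

Given a differentiable function $f:\R^n\to\R$, a point $x_0\in\R^n$, and positive step sizes $\alpha_0,\alpha_1,\dots$, the gradient method computes
\begin{equation}
\label{eq:gm}
x_{k+1}=x_k-\alpha_k\nabla f(x_k),\qquad k=0,1,2,\dots
\end{equation}
For the functions met in applications, bounded iterates with small step sizes are known to converge \cite{AMA,ABS,Josz}. Much less is known about how they converge. For continuous gradient trajectories of analytic functions, Thom conjectured that the limit is approached along a single direction \cite{Thom}, and this is now a theorem \cite{KMP}. As far as we know, its counterpart for \eqref{eq:gm} has remained open, even for polynomials. The same question arises when the iterates are unbounded, as is common when training classifiers. Convergence of $x_k/\|x_k\|$ is then assumed \cite{GLSS}, replaced by statements about subsequences \cite{LL}, or proved for particular models (see Section \ref{sec:lit}). Theorem \ref{thm:main} answers both questions.

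We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the Euclidean inner product and norm. Definable means definable, with parameters, in a fixed o-minimal structure on the real field \cite{vdD}. The structure need not be polynomially bounded, so functions built from polynomials, exponentials and logarithms are allowed \cite{Wilkie}.

\begin{theorem}
\label{thm:main}
Let $f:\R^n\to\R$ be definable and continuously differentiable, let $L>0$, and let $\bar\alpha\in(0,1/L)$. Let $(x_k)$ satisfy \eqref{eq:gm} with $\alpha_k\in(0,\bar\alpha]$, and let $x^*\in\R^n$ differ from every $x_k$. Assume that one of the following holds:
\begin{enumerate}
\item $x_k\to x^*$, $\nabla f(x^*)=0$, and $\nabla f$ is $L$-Lipschitz near $x^*$;
\item $\|x_k\|\to\infty$ and $\nabla f$ is $L$-Lipschitz on $\R^n$;
\item $\|x_k\|\to\infty$, $f$ is bounded below, and, for all large $k$, $\nabla f$ is $L$-Lipschitz near each point of the segment $[x_k,x_{k+1}]$.
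\end{enumerate}
Then
\begin{equation*}
\sum_{k=0}^\infty\left\|\frac{x_{k+1}-x^*}{\|x_{k+1}-x^*\|}-\frac{x_k-x^*}{\|x_k-x^*\|}\right\|<\infty.
\end{equation*}
In particular, $(x_k-x^*)/\|x_k-x^*\|$ converges.
\end{theorem}

The step sizes may vary arbitrarily, and the critical point may be degenerate or nonisolated. The first case is local, so it covers every real analytic function after multiplication by a semi-algebraic $C^2$ cutoff. In that case $1/L$ cannot be replaced by a larger number: for $f(x)=Lx^2/2$ and a constant step size in $(1/L,2/L)$, the iterates tend to zero with alternating signs. We do not know whether $1/L$ can be replaced by $2/L$ in the other two cases. The third case requires no global Lipschitz constant, which leads to the following statement.

\begin{corollary}
\label{cor:main}
Let $f:\R^n\to\R$ be definable, twice continuously differentiable, and bounded below. Let $(x_k)$ satisfy \eqref{eq:gm} with a constant step size $\alpha$ such that, in operator norm,
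\begin{equation*}
\limsup_{k\to\infty}\ \max_{x\in[x_k,x_{k+1}]}\|\nabla^2f(x)\|<1/\alpha.
\end{equation*}
If $(x_k)$ is not eventually constant, then either it converges to a critical point $x^*$ and $(x_k-x^*)/\|x_k-x^*\|$ converges, or $\|x_k\|\to\infty$ and $x_k/\|x_k\|$ converges.
\end{corollary}

\begin{example}
Given data $X_i\in\R^{N\times d}$, $z_i\in\R^d$ and $c_i\in\R^N$, training the weights $W\in\R^{d\times d}$ of an attention layer with the logistic loss amounts to minimizing
\begin{equation*}
f(W)=\sum_{i=1}^m\log\big(1+\exp(-\langle c_i,\operatorname{softmax}(X_iWz_i)\rangle)\big).
\end{equation*}
This function is in general neither convex nor coercive, and the model is not homogeneous. In \cite{TLTO}, a limit direction is shown to exist, and is identified, under conditions on the data or on the initial point. Now $f$ is nonnegative and definable in the real exponential field. Its Hessian is bounded by some $L>0$, since the softmax and its first two derivatives are bounded. By Corollary \ref{cor:main}, for all data, all initial points, and every constant step size below $1/L$, the weights either converge or tend to infinity along a single direction.
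\end{example}

We derive Theorem \ref{thm:main} from a result on curves that follow the gradient only roughly. For $x\neq0$, write
\begin{equation}
\label{eq:polar}
r:=\|x\|,\qquad \theta:=x/r,\qquad \nabla f(x)=b\,\theta+p\quad\text{with } b\in\R,\ p\perp\theta.
\end{equation}

\begin{lemma}
\label{lem:main}
Let $f:\R^n\to\R$ be definable and continuously differentiable, let $q,\gamma\in(0,1)$, and let $\omega:(0,\infty)\to[0,\infty)$ be definable with $\int_0^\infty\omega(r)\,dr/r<\infty$. There exist $r_0\in(0,1)$ and $c>0$ with the following property. Let $x(\cdot)$ be a piecewise $C^1$ curve, defined on a compact interval, with values in $\{0<r\le r_0\}\cup\{r\ge1/r_0\}$. Write $x'=-(\beta\theta+v)$ with $\beta\in\R$ and $v\perp\theta$. If, almost everywhere, $x'\neq0$ and
\begin{gather}
\|x'+\nabla f(x)\|\le q\|x'\|,\label{eq:H1}\\
\langle p,v\rangle\ge\gamma\|p\|\big(\|p\|-\omega(r)\|x'\|\big),\qquad \gamma\|v\|\le\|p\|+\omega(r)\|x'\|,\label{eq:H2}
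\end{gather}
then the curve $\theta=x/\|x\|$ has length at most $c$.
\end{lemma}

Condition \eqref{eq:H1} alone is not enough, since logarithmic spirals satisfy it for $f(x)=\|x\|^2/2$. Condition \eqref{eq:H2} asks that the spherical part of the motion be a descent motion in its own right. We will see that the polygon through the iterates has this property, because a definable Lipschitz gradient is almost homogeneous of degree one at the origin and at infinity (Proposition \ref{prop:hom}).

The idea behind Lemma \ref{lem:main} comes from Josz \cite[Propositions 5, 7 and 8]{Josz}. He cuts the line of function values at finitely many points and builds one desingularizing function that is valid across all the critical values. Integrating it gives a length formula for continuous and discrete trajectories, whichever critical values they visit. We carry this out in the plane of pairs $(-f(x),\|x\|)$. The finitely many critical values become finitely many curves, and the desingularizing function depends on two variables (Proposition \ref{prop:KL}). The new difficulty is that it is not monotone along trajectories, so each of its levels may be crossed many times. We show that successive crossings cancel, up to the variation of a bounded definable function (Proposition \ref{prop:length}).

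The same two propositions apply to pairs made of a time and an energy. This extends the finite length theorems of \L{}ojasiewicz and Kurdyka to nonautonomous systems.

\begin{theorem}
\label{thm:time}
Let $I\subset\R$ be an open interval, possibly unbounded, let $X\subset\R^n$ be open and bounded, and let $F:I\times X\to\R$ be definable and continuously differentiable. There exists $c>0$ such that, for all $\epsilon>0$ and all $[t_0,t_1]\subset I$, every solution $x:[t_0,t_1]\to X$ of
\begin{equation}
\label{eq:time}
\epsilon\,x'(t)=-\nabla_xF(t,x(t))
\end{equation}
satisfies $\int_{t_0}^{t_1}\|x'(t)\|\,dt\le c$.
\end{theorem}

Nothing is assumed about $F$ at the ends of $I$. For instance, if $f$ and $g$ are analytic, then bounded solutions of $x'=-\nabla f(x)-\nabla g(x)/\log t$ converge as $t\to\infty$. Uniformity in $\epsilon$ gives compactness in the vanishing viscosity limit with no assumption on the critical points.

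\begin{corollary}
\label{cor:time}
In the setting of Theorem \ref{thm:time}, let $t_0<t_1$ and let $x_j(\cdot)$ solve \eqref{eq:time} on $[t_0,t_1]$ with $\epsilon=\epsilon_j\to0$, taking values in a fixed compact subset of $X$. Then a subsequence converges pointwise to a function $x(\cdot)$ of bounded variation, and $\nabla_xF(t,x(t))=0$ for all but countably many $t$.
\end{corollary}

Earlier work is discussed in Section \ref{sec:lit}. Section \ref{sec:prelim} gathers facts on definable functions and level crossings, and Section \ref{sec:KL} establishes the inequality in two variables and its length formula. Lemma \ref{lem:main}, Theorem \ref{thm:main} and Theorem \ref{thm:time} are proved in Sections \ref{sec:lemma}, \ref{sec:main} and \ref{sec:time}, each theorem together with its corollary.

\section{Literature review}
\label{sec:lit}

\L{}ojasiewicz \cite{Loj} showed that bounded gradient trajectories of analytic functions have finite length, and Kurdyka \cite{Kur} did so for definable functions. Thom's conjecture was proved in 2000 by Kurdyka, Mostowski and Parusi\'nski \cite{KMP}, in the stronger form that the radial projection has finite length. Their proof uses control functions that depend on $f(x)$ and $\|x\|$, and we owe this choice of variables to them. The result was extended to polynomially bounded structures by Kurdyka and Parusi\'nski \cite{KP}, and to unbounded trajectories of semi-algebraic functions by Grandjean \cite{Gra}. In 2026, Do, Jentzen and Kuckuck \cite{DJK} addressed the conjecture at infinity and obtained finite spherical length for gradient trajectories of definable potentials. Although Lemma \ref{lem:main} covers exact gradient trajectories, we therefore claim no novelty for them, and we have not compared our argument with theirs in that case. Choi and Hung \cite{CH} treated nonlinear evolution equations by way of perturbed analytic gradient flows. In \eqref{eq:H1}, the perturbation may be a fixed fraction of the velocity. This is needed for \eqref{eq:gm} when the Hessian at the limit is nonzero. Without definability, the conjecture fails even for convex functions \cite{DHL}.

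In discrete time, the Kurdyka-\L{}ojasiewicz inequality has mainly served to bound the length of the iterates themselves \cite{AMA,ABS,Josz}. This gives no control on their radial projection, where each step is divided by the distance to the limit. Directions have been studied for quadratic functions, for which Akaike \cite{Aka} showed that exact line search ends up alternating between two of them, and in the literature on implicit bias. Soudry et al.\ \cite{SHNGS} proved directional convergence for logistic regression with separable data. Ji et al.\ \cite{JDST} showed that it can fail for other convex losses. Ji and Telgarsky \cite{JT} proved it for the gradient flow of definable homogeneous networks once the data are correctly classified. The closest result to Theorem \ref{thm:main} that we know of is due to Cai et al.\ \cite{CZWMLB}. It covers the gradient method for smooth, nearly homogeneous networks with the exponential loss, once the loss is below a threshold. These works also describe the limit direction, which Theorem \ref{thm:main} does not do. On the other hand, Theorem \ref{thm:main} needs no homogeneity, no separability, and no particular loss.

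For nonautonomous systems, convergence theorems of \L{}ojasiewicz type usually require the time-dependent part to decay fast enough \cite{HT,CJ}. D'Acunto and Kurdyka \cite{DK} bounded lengths uniformly in a definable family, with the parameter frozen along each trajectory. Daniilidis and Drusvyatskiy \cite{DD} bounded the length of definable sweeping processes. From \cite{Kur,DK,DD} we borrow the device of estimating a supremum along a definable curve that nearly attains it. The limit $\epsilon\to0$ in \eqref{eq:time} was analyzed by Zanini \cite{Zan} under transversality conditions, and by Agostiniani and Rossi \cite{AR} when the critical points of each $F(t,\cdot)$ are isolated. The main obstacle there is that the energy identity does not bound the total variation of the solutions. Almi et al.\ \cite{AFKS} allow degenerate critical points, but replace \eqref{eq:time} by a different approximation scheme. Theorem \ref{thm:time} supplies the missing bound for definable energies in finite dimension.

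\section{Definable functions and level crossings}
\label{sec:prelim}

Sets and functions described by first-order formulas in definable data, such as suprema, limits and derivatives, are definable. We also use the following facts \cite[Chapters 3, 6 and 7]{vdD}.
\begin{enumerate}
\item[(D1)] From a definable family of nonempty sets, one can select a point in each set in a definable way.
\item[(D2)] Given finitely many definable subsets of $\R^2$ and definable functions on $\R^2$, there is a finite set $T\subset\R$ with the following property. For each component $J$ of $\R\setminus T$, the strip $J\times\R$ is partitioned by the \emph{graphs} of definable $C^1$ functions $\zeta_1<\dots<\zeta_l$ on $J$ and by the open \emph{bands} between, above and below them. Each graph or band is contained in or disjoint from each given set, and each given function is $C^1$ on each band.
\item[(D3)] A definable function of one variable is $C^1$ and monotone on each of finitely many open intervals, which cover its domain up to a finite set. The number of intervals and exceptional points is bounded in a definable family. Hence a bounded definable function of one variable has an integrable derivative, and a uniformly bounded definable family of functions on $\R$ has uniformly bounded total variation.
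\end{enumerate}
We adopt the conventions $\sup\emptyset=0$, $0/0=0$, and $c/0=\infty$ for $c>0$.

\begin{proposition}
\label{prop:cross}
Let $t,y:[\tau_0,\tau_1]\to\R$ be Lipschitz, with $t$ nondecreasing. Let $\rho:\R^2\to\R$ be a Borel function that is bounded along the curve $(t,y)$. Let $N:\R\to[0,\infty)$ be integrable and such that $\sup|\rho(\cdot,\xi)|+\operatorname{Var}\rho(\cdot,\xi)\le N(\xi)$ for all $\xi\in\R$. Then
\begin{equation*}
\left|\int_{\tau_0}^{\tau_1}\rho(t(\tau),y(\tau))\,y'(\tau)\,d\tau\right|\le\int_\R N(\xi)\,d\xi.
\end{equation*}
\end{proposition}
\begin{proof}
The area formula \cite[Section 3.3]{EG} states that, for integrable $g$,
\begin{equation*}
\int_{\tau_0}^{\tau_1}g(\tau)|y'(\tau)|\,d\tau=\int_\R\ \sum_{\tau\in y^{-1}(\xi)}g(\tau)\,d\xi.
\end{equation*}
Take $g=1$, and then the indicator of the set where $y'$ is zero or undefined. We find that, for almost every $\xi$, the set $y^{-1}(\xi)$ is finite and $y'$ exists and is nonzero on it. The signs of $y'$ at consecutive points of this set must then alternate. Now take $g=\rho(t,y)\operatorname{sign}y'$. The sum becomes an alternating sum of values of $\rho(\cdot,\xi)$ at nondecreasing arguments. Grouping its terms in pairs, with at most one left over, bounds its absolute value by $N(\xi)$.
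\end{proof}

Let $f$ be definable and continuously differentiable, and suppose that $\nabla f$ is $L$-Lipschitz near $x$. By (D3), the limit
\begin{equation*}
H_x(d):=\lim_{\delta\searrow0}\frac{\nabla f(x+\delta d)-\nabla f(x)}{\delta}
\end{equation*}
exists for every $d\in\R^n$. The map $H_x$ is positively homogeneous and $L$-Lipschitz. If $\nabla f$ were homogeneous of degree one, we would have $H_x(x)=\nabla f(x)$. The next result says that this identity nearly holds.

\begin{proposition}
\label{prop:hom}
Let $f:\R^n\to\R$ be definable and continuously differentiable, and let $L,A>0$. Let $U$ be the set of $x\neq0$ such that $\|\nabla f(x)\|\le A\|x\|$ and $\nabla f$ is $L$-Lipschitz near $x$. There is a bounded definable function $\omega_0:(0,\infty)\to[0,\infty)$ with $\int_0^\infty\omega_0(r)\,dr/r<\infty$ such that
\begin{equation*}
\|H_x(\mu x)-\mu\nabla f(x)\|\le|\mu|\,\|x\|\,\omega_0(\|x\|),\qquad\forall x\in U,\ \forall\mu\in\R.
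\end{equation*}
\end{proposition}
\begin{proof}
Let $\omega_0(r)$ be the supremum of $\|H_{r\theta}(\mu\theta)-\mu\nabla f(r\theta)/r\|$ over $\mu=\pm1$ and unit vectors $\theta$ with $r\theta\in U$. Then $\omega_0\le L+A$, and the stated inequality holds by positive homogeneity. Where $\omega_0(r)>0$, use (D1) to select $\theta(r)$ and $\mu(r)$ achieving at least half of the supremum. The function $G(r):=\nabla f(r\theta(r))/r$ is bounded and definable. For all but finitely many $r$, taking right and left derivatives in the identity $\nabla f(r\theta(r))=rG(r)$ gives
\begin{equation*}
H_{r\theta}\big(\pm(\theta+r\theta')\big)=\pm(G+rG').
\end{equation*}
Since $H_{r\theta}$ is $L$-Lipschitz, it follows that $\omega_0(r)/2\le r(L\|\theta'(r)\|+\|G'(r)\|)$. We conclude by (D3).
\end{proof}

\section{Uniform Kurdyka-\L{}ojasiewicz inequality in two variables}
\label{sec:KL}

Both theorems involve two scalar quantities $t,u$ and a bounded vector $\theta$ whose variations are tied by the chain rule. The following definition isolates this situation.

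\begin{definition}
\label{def:system}
A \emph{definable system} consists of a definable set $M$ and definable maps $t,u,a,b:M\to\R$, $s:M\to[0,\infty)$ and $\theta:M\to\R^n$, with $\theta$ bounded, such that along every definable curve in $M$
\begin{equation}
\label{eq:chain}
|a\,t'+b\,u'|\le s\,\|\theta'\|
\end{equation}
for all but finitely many values of the parameter. For a point $(t,u)\in\R^2$, we let $\kappa(t,u)\in[0,\infty]$ be the supremum of $|b|/s$ over the fiber of $M$ above that point.
\end{definition}

We use $t,u$ both for the maps and for the coordinates of the plane. When $u$ is a function of $\theta$ alone, $b=1$ and $s$ is the norm of its gradient, $1/\kappa$ is the smallest gradient norm on a level set. The first item below is then the usual Kurdyka-\L{}ojasiewicz inequality, on all levels at once as in \cite{Josz}.

\begin{proposition}
\label{prop:KL}
For every definable system, there exist a finite set $T\subset\R$, a partition of $(\R\setminus T)\times\R$ into finitely many graphs and bands, a number $R>0$, definable functions $\psi,w:\R^2\to\R$, and an integrable definable function $\nu:\R\to(0,\infty)$ such that:
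\begin{enumerate}
\item on each band, $\psi$ is $C^1$, $\partial_u\psi>\kappa$, and $\psi(t,\cdot)$ maps each vertical section of the band onto $(0,R)$;
\item $w=-\partial_t\psi/\partial_u\psi$ on each band, and $w=\zeta'(t)$ on each graph $u=\zeta(t)$;
\item at every point of $M$ with $t\notin T$,
\begin{equation}
\label{eq:drift}
|a+b\,w(t,u)|\le\nu(t)\,s.
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that $\kappa=\infty$ on a segment $\{t\}\times(u_0,u_1)$. By (D1), there is a definable curve above this segment, parametrized by $u$, along which $|b|>s/(u-u_0)$. By \eqref{eq:chain}, $|b|\le s\|\theta'\|$ off a finite set. Hence $\|\theta'\|>1/(u-u_0)$, contradicting (D3). So $\{\kappa=\infty\}$ has empty interior.

Above each point where $0<\kappa<\infty$, select definably a point of $M$ at which $|b|>\kappa s/2$, and let $\Theta(t,u)$ be the value of $\theta$ there. Set $\Theta:=0$ elsewhere. By (D2), there is a partition such that, on each band, $\kappa$ is finite and either zero or positive throughout, $\kappa$ and $\Theta$ are $C^1$, and each $\partial_u\Theta_i$ has a constant sign $\sigma_i\in\{-1,0,1\}$. Applying \eqref{eq:chain} above vertical segments and using continuity, we get $\kappa\le2\|\partial_u\Theta\|$ on each band. Therefore
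\begin{equation*}
\varphi(t,u):=2\sum_{i=1}^n\sigma_i\Theta_i(t,u)+\frac{u}{\sqrt{1+u^2}}
\end{equation*}
satisfies $\partial_u\varphi>\kappa$ on the band. Also $|\varphi|\le R/2$, where $R:=4n\sup_M\|\theta\|+2$. Let $\varphi_-(t)<\varphi_+(t)$ be the limits of $\varphi(t,\cdot)$ at the two ends of the section. After enlarging $T$, they are $C^1$. Set
\begin{equation*}
\psi:=R\,\frac{\varphi-\varphi_-}{\varphi_+-\varphi_-}
\end{equation*}
on each band, and $\psi:=0$ off the bands. Since $\varphi_+-\varphi_-\le R$, the first item holds. Define $w$ by the second item, with $w:=0$ on $T\times\R$.

Consider now a definable curve in $M$ parametrized by $t$, and let $y:=\psi(t,u)$ along it. Up to a finite set, its domain splits into finitely many intervals on each of which $(t,u)$ stays in one graph or one band. On a graph, $u'=w$. On a band, $y'=\partial_u\psi\,(u'-w)$ and $|b|\le\kappa s\le s\,\partial_u\psi$. In both cases $|b|\,|u'-w|\le s|y'|$. By \eqref{eq:chain}, for all but finitely many $t$,
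\begin{equation}
\label{eq:curve}
|a+bw|\le s\,(\|\theta'\|+|y'|).
\end{equation}
The function $\|\theta'\|+|y'|$ is integrable by (D3).

Let $\nu_0(t)$ be the supremum of $|a+bw|/s$ over the points of $M$ with a given value of $t$. If $\nu_0=\infty$ on an interval $(t_0,t_1)$, then we can select a curve along which $|a+bw|>s/(t-t_0)$, which contradicts \eqref{eq:curve}. So $\nu_0$ is finite off a finite set, which we add to $T$. Where $0<\nu_0<\infty$, select a curve along which $|a+bw|>s\nu_0/2$. Then \eqref{eq:curve} shows that $\nu_0$ is integrable. It remains to take $\nu(t):=\nu_0(t)+1/(1+t^2)$ off $T$ and $\nu:=1$ on $T$.
\end{proof}

We next integrate along planar curves that need not be definable. This is our counterpart of the length formula of \cite{Josz}. The weight $h$ will let us slow down $\psi$ where it is too steep, and reverse its sign where needed.

\begin{proposition}
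\label{prop:length}
Consider a definable system, with $w$ as in Proposition \ref{prop:KL}. Let $(h_\epsilon)_{\epsilon>0}$ be a definable family of functions $\R^2\to\R$ with $|h_\epsilon|\le\kappa$. There exists $C>0$ with the following property. If $\epsilon>0$, if $(t,u):[\tau_0,\tau_1]\to\R^2$ is Lipschitz with $t$ strictly increasing, and if $e$ is an integrable function such that
\begin{equation*}
e\le h_\epsilon(t,u)\,\big(w(t,u)\,t'-u'\big)\qquad\text{almost everywhere,}
\end{equation*}
then $\int_{\tau_0}^{\tau_1}e\,d\tau\le C$.
\end{proposition}
\begin{proof}
We have $t(\tau)\in T$ for only finitely many $\tau$. On the set of times spent in a graph, the locally Lipschitz function $u-\zeta(t)$ vanishes. Its derivative $u'-wt'$ thus vanishes almost everywhere on that set, and $e\le0$ there. It therefore suffices to bound the integral of $e$ over the times spent in one band $B$, lying above an interval $J$.

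Extend $\psi|_B$ to $J\times\R$ by $0$ below $B$ and by $R$ above $B$. For $\delta\in(0,R/2)$, let $\psi_\delta$ be this extension truncated to the range $[\delta,R-\delta]$. Then $\psi_\delta$ is locally Lipschitz on $J\times\R$. This is clear on $B$. If $(\bar t,\bar u)$ lies on or below the lower boundary of $B$, choose $(\bar t,u_1)\in B$ with $\psi(\bar t,u_1)<\delta$. By continuity on $B$ and monotonicity in $u$, we have $\psi_\delta(t,u)=\delta$ for all $t$ near $\bar t$ and all $u<u_1$. The upper boundary is handled in the same way.

Define $\rho_\epsilon$ on $J\times(0,R)$ by
\begin{equation*}
\rho_\epsilon(t,\psi(t,u)):=-\frac{h_\epsilon(t,u)}{\partial_u\psi(t,u)},\qquad(t,u)\in B,
\end{equation*}
and by zero elsewhere. This is a definable family with $|\rho_\epsilon|\le1$. By (D3), there is $N_0$ such that $\operatorname{Var}\rho_\epsilon(\cdot,\xi)\le N_0$ for all $\epsilon$ and $\xi$.

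Let $J'\subset J$ be a compact interval. On the compact interval $t^{-1}(J')$, the function $y:=\psi_\delta(t,u)$ is Lipschitz. On its subset $S:=\{\delta<y<R-\delta\}$ we have $y'=\partial_u\psi\,(u'-wt')$ almost everywhere, while $y'=0$ almost everywhere off $S$. By Proposition \ref{prop:cross},
\begin{equation*}
\int_Se\,d\tau\le\int_{t^{-1}(J')}\rho_\epsilon(t,y)\,y'\,d\tau\le(N_0+1)R.
\end{equation*}
As $\delta$ decreases to zero and $J'$ increases to $J$, the set $S$ increases to the set of times spent in $B$. We conclude by dominated convergence.
\end{proof}

\section{Proof of Lemma \ref{lem:main}}
\label{sec:lemma}

With the notation \eqref{eq:polar}, let $P:=\|p\|$ and consider
\begin{equation*}
M:=\R^n\setminus\{0\},\qquad t:=-f,\qquad u:=r,\qquad a:=1,\qquad s:=rP,
\end{equation*}
together with $b$ and $\theta$. Along any differentiable curve, $t'+br'=-r\langle p,\theta'\rangle$, so this is a definable system. Let $\kappa$ be as in Definition \ref{def:system} and let $w,\nu,T$ be given by Proposition \ref{prop:KL}. Set $\sigma:=\operatorname{sign}w$. Inequality \eqref{eq:drift} reads
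\begin{equation}
\label{eq:bw}
|1+bw|\le\nu rP\qquad(t\notin T).
\end{equation}
Here and below, $w,\sigma,\kappa$ are evaluated at $(t,r)$, $\nu$ at $t$, and $\omega$ at $r$.

By (D3) and the integrability of $\omega(r)/r$, the function $\omega$ tends to zero at $0$ and at $\infty$. Thus its supremum $\bar\omega$ over $(0,r_0]\cup[1/r_0,\infty)$ tends to zero with $r_0$. We take $r_0$ small enough that $\bar\omega\le(1-q)/4$, and will decrease it once more at the end. The letter $K$ denotes positive constants that depend only on $q$ and $\gamma$. The letter $C$ denotes constants that depend neither on the curve nor on $r_0$.

Let $x(\cdot)$ be as in the lemma and let $V:=\|x'\|$. We have $r'=-\beta$ and $\theta'=-v/r$. By \eqref{eq:H1},
\begin{equation}
\label{eq:basic}
|b|\le2V,\quad P\le2V,\quad(1-q)V\le|b|+P,\quad t'=b\beta+\langle p,v\rangle\ge(1-q)V^2.
\end{equation}
In particular $t$ is strictly increasing, so \eqref{eq:bw} holds at all but finitely many times, and
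\begin{equation}
\label{eq:nu}
\int\nu V^2\,d\tau\le\frac1{1-q}\int_\R\nu(t)\,dt\le C.
\end{equation}
In view of \eqref{eq:H2}, we need to bound the integrals of $P/r$ and $\omega V/r$. We estimate each in terms of the other.

We begin with $P/r$. Since $wt'-r'=\beta(1+bw)+w\langle p,v\rangle$, it follows from \eqref{eq:bw} and \eqref{eq:H2} that, when $w\neq0$,
\begin{equation}
\label{eq:sign}
\sigma\,(wt'-r')\ge\gamma|w|P\left(P-\frac{1-q}{2}\,\eta V\right),\quad\text{where}\quad\eta:=\frac{2}{1-q}\left(\omega+\frac{\nu r}{\gamma|w|}\right).
\end{equation}
Note that $\eta$ is a positive definable function of $(t,r)$. Let $Z$ be the set of $(t,r)\in\R\times(0,\infty)$ such that $w\neq0$ and $\eta\le1$. Define
\begin{equation*}
h:=\sigma\min\{\kappa,1/(r\eta)\}\ \text{ on }Z,\qquad h:=0\ \text{ elsewhere.}
\end{equation*}

Suppose that $(t,r)\in Z$. By \eqref{eq:basic} and $\eta\le1$, the parenthesis in the first formula of \eqref{eq:sign} is at least $(P-\eta|b|)/2$. If $P>\eta|b|$, then $|h|rP=\min\{\kappa rP,P/\eta\}\ge|b|$ by the definition of $\kappa$. If $P\le\eta|b|$, then $|h|rP\le P/\eta\le|b|$. In both cases $|h|rP(P-\eta|b|)\ge|b|(P-\eta|b|)$. Hence
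\begin{subequations}
\begin{align}
\frac{2r}{\gamma}\,h\,(wt'-r')&\ge|bw|\,(P-\eta|b|)\label{eq:a}\\
&=|bw|P-\frac{2}{1-q}\left(\omega|b|\,|bw|+\frac{\nu rb^2}{\gamma}\right)\label{eq:b}\\
&\ge P-K(\omega V+\nu rV^2).\label{eq:c}
\end{align}
\end{subequations}
Equality \eqref{eq:b} is the definition of $\eta$. For \eqref{eq:c}, we use $1-\nu rP\le|bw|\le1+\nu rP$, the bounds $|b|,P\le2V$, and $\omega\le1$.

Suppose instead that $(t,r)\notin Z$. Since $\omega\le(1-q)/4$, we then have $|w|\le K\nu r$. By \eqref{eq:bw}, $1\le|bw|+\nu rP\le K\nu rV$, and so $P\le2V\le K\nu rV^2$. As $h=0$, the left-hand side of \eqref{eq:a} is again at least the expression in \eqref{eq:c}, after increasing $K$.

We now divide by $r$ and apply Proposition \ref{prop:length} to the single weight $h$. Together with \eqref{eq:nu}, this gives
\begin{equation}
\label{eq:first}
\int\frac Pr\,d\tau\le C+K\int\frac{\omega V}{r}\,d\tau.
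\end{equation}

We turn to $\omega V/r$. We claim that, almost everywhere,
\begin{equation}
\label{eq:radial}
V\le\frac{4}{1-q}\,\sigma r'+K(P+\nu rV^2).
\end{equation}
Assume first that $\nu rP<1$ and $P\le(1-q)V/2$. Then $bw<0$ by \eqref{eq:bw}, and $b\beta\ge(1-q)V^2-PV\ge(1-q)V^2/2$ by \eqref{eq:basic}. Hence $\sigma r'=b\beta/|b|\ge(1-q)V/4$, which gives \eqref{eq:radial}. In the remaining cases, either $V\le\nu rPV\le2\nu rV^2$ or $V\le2P/(1-q)$. Then \eqref{eq:radial} follows from $|r'|\le V$.

By (D3), the total variation of $\sigma(\cdot,r)$ is bounded independently of $r$. We may thus apply Proposition \ref{prop:cross} with $y=r$ and $\rho(t,r)=\sigma(t,r)\omega(r)/r$, extended by zero to $r\le0$. It yields
\begin{equation*}
\left|\int\frac{\sigma\omega}{r}\,r'\,d\tau\right|\le C\int_0^\infty\frac{\omega(r)}{r}\,dr.
\end{equation*}
Multiplying \eqref{eq:radial} by $\omega/r$, integrating, and using \eqref{eq:nu}, we obtain
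\begin{equation}
\label{eq:second}
\int\frac{\omega V}{r}\,d\tau\le C+K\bar\omega\int\frac Pr\,d\tau.
\end{equation}

Both integrals are finite, since the curve is defined on a compact interval and avoids the origin. We may use the same $K$ in \eqref{eq:first} and \eqref{eq:second}. Decrease $r_0$ so that $K^2\bar\omega\le1/2$. The two inequalities then bound both integrals independently of the curve. Finally, by \eqref{eq:H2},
\begin{equation*}
\int\|\theta'\|\,d\tau=\int\frac{\|v\|}{r}\,d\tau\le\frac1\gamma\int\frac{P+\omega V}{r}\,d\tau\le C.
\end{equation*}

\section{Proof of Theorem \ref{thm:main}}
\label{sec:main}

After a translation, $x^*=0$. No iterate is critical, since the sequence would otherwise be eventually constant, which is excluded in all three cases.

We first show that, after slightly increasing $L$ while keeping $q:=\bar\alpha L<1$, the following holds for all large $k$:
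\begin{equation}
\label{eq:reduce}
\|\nabla f(x_k)\|\le L\|x_k\|,\quad\text{and $\nabla f$ is $L$-Lipschitz near each point of }[x_k,x_{k+1}].
\end{equation}
This is immediate in the first case. In the second, it follows from $\|\nabla f(x_k)\|\le L\|x_k\|+\|\nabla f(0)\|$. In the third, for large $k$ we have $f(x_k)-f(x_{k+1})\ge\alpha_k\|\nabla f(x_k)\|^2/2$ and $\|\nabla f(x_{k+1})\|\le(1+\alpha_kL)\|\nabla f(x_k)\|$. Thus
\begin{equation*}
\|\nabla f(x_{k+1})\|^2-\|\nabla f(x_k)\|^2\le3L\alpha_k\|\nabla f(x_k)\|^2\le6L\,(f(x_k)-f(x_{k+1})).
\end{equation*}
Since $f$ is bounded below, the gradients are bounded, and \eqref{eq:reduce} follows.

Fix $k$ satisfying \eqref{eq:reduce}. Let $g:=\nabla f(x_k)$, $V:=\|g\|$, and $x(\tau):=x_k-\tau g$ for $\tau\in[0,\alpha_k]$. We check the hypotheses of Lemma \ref{lem:main} on this segment, with $\gamma$ and $\omega$ independent of $k$. We have
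\begin{equation}
\label{eq:segment}
\|\nabla f(x(\tau))-g\|\le qV,\qquad\|x(\tau)-x_k\|\le q\|x_k\|.
\end{equation}
The first inequality is \eqref{eq:H1}. The second gives $(1-q)\|x_k\|\le\|x(\tau)\|\le2\|x_k\|$. Together they show that the segment lies in the set $U$ of Proposition \ref{prop:hom} with $A:=2L/(1-q)$. Let $\omega_0$ be the corresponding function, and let
\begin{equation*}
\omega_1(r):=\sup\left\{\omega_0(\tilde r):\ \tfrac{1-q}{2}\,r\le\tilde r\le\tfrac{2}{1-q}\,r\right\}.
\end{equation*}
This function is definable. Since $\omega_0$ is bounded, and monotone near $0$ and near $\infty$, we have $\int_0^\infty\omega_1(r)\,dr/r<\infty$.

Fix $\bar\tau\in[0,\alpha_k]$. Let $r,\theta,p$ refer to the point $x(\bar\tau)$, and write $g=\beta\theta+v$ with $v\perp\theta$. For $\tau\in[0,\bar\tau]$, consider the affine function
\begin{equation*}
\ell(\tau):=\langle x(\tau),\theta\rangle=r+(\bar\tau-\tau)\beta.
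\end{equation*}
By \eqref{eq:segment}, $\langle x_k,x(\bar\tau)\rangle\ge(1-q)\|x_k\|^2$, so that $(1-q)\|x_k\|/2\le\ell(0)\le\|x_k\|$. Hence $\ell$ is positive on $[0,\bar\tau]$, and $\lambda:=r/\ell(0)$ lies in $[1-q,\,4/(1-q)]$. From $x(\tau)=\ell\theta+(\bar\tau-\tau)v$ we get
\begin{equation*}
g=\frac{\beta}{\ell}\,x(\tau)+\frac r\ell\,v.
\end{equation*}
Using that $H_{x(\tau)}$ is $L$-Lipschitz, and then Proposition \ref{prop:hom} with $\mu=-\beta/\ell$, we find for almost every $\tau$ that
\begin{equation*}
\left\|\frac{d}{d\tau}\frac{\nabla f(x(\tau))}{\ell(\tau)}\right\|
=\frac1\ell\left\|H_{x(\tau)}(-g)+\frac\beta\ell\nabla f(x(\tau))\right\|
\le\frac{Lr\|v\|+2\|x_k\|\,\omega_1(r)V}{\ell^2}.
\end{equation*}
Now $\int_0^{\bar\tau}\ell^{-2}d\tau=\bar\tau/(r\,\ell(0))$ and $\bar\tau L\le q$. We integrate over $[0,\bar\tau]$, multiply by $r$, and project onto the orthogonal complement of $\theta$. This gives
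\begin{equation}
\label{eq:tangential}
\|p-\lambda v\|\le q\lambda\|v\|+\delta,\qquad\text{where }\ \delta:=\frac{4\,\omega_1(r)V}{(1-q)L}.
\end{equation}

We deduce \eqref{eq:H2} from \eqref{eq:tangential}. Let $P:=\|p\|$, $Q:=\lambda\|v\|$, $\gamma:=(1-q)^2/50$ and $D:=5/(1-q)$. By \eqref{eq:tangential},
\begin{equation*}
(1-q)Q\le P+\delta,\qquad P\le2Q+\delta,\qquad\lambda\langle p,v\rangle\ge(1-q)Q^2-\delta Q.
\end{equation*}
The first inequality and $\lambda\ge1-q$ give $\gamma\|v\|\le P+\delta$. If $P\ge D\delta$, then $Q\ge2P/5$ and $\delta\le(1-q)Q/2$, so
\begin{equation*}
\langle p,v\rangle\ge\frac{(1-q)Q^2}{2\lambda}\ge\gamma P^2.
\end{equation*}
If $P<D\delta$, then $\|v\|\le(D+1)\delta/\gamma$, so
\begin{equation*}
\langle p,v\rangle\ge-P\|v\|\ge\gamma P\big(P-D\delta-(D+1)\delta/\gamma^2\big).
\end{equation*}
In both cases, \eqref{eq:H2} holds at $\bar\tau$ with
\begin{equation*}
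\omega:=\frac{4\,(D+(D+1)/\gamma^2)}{(1-q)L}\,\omega_1.
\end{equation*}

Let $r_0$ and $c$ be given by Lemma \ref{lem:main}. There is $k_0$ such that, for all $k\ge k_0$, \eqref{eq:reduce} holds and the segment $[x_k,x_{k+1}]$ lies in $\{0<r\le r_0\}\cup\{r\ge1/r_0\}$. For every $k_1>k_0$, the lemma applies to the polygon through $x_{k_0},\dots,x_{k_1}$, and so
\begin{equation*}
\sum_{k=k_0}^{k_1-1}\left\|\frac{x_{k+1}}{\|x_{k+1}\|}-\frac{x_k}{\|x_k\|}\right\|\le c.
\end{equation*}
Letting $k_1\to\infty$ proves the theorem.

\begin{proof}[Proof of Corollary \ref{cor:main}]
Choose $L$ strictly between the upper limit in the statement and $1/\alpha$. After discarding finitely many iterates, $\nabla f$ is $L$-Lipschitz near each point of each segment, and near the limit of the sequence if there is one. No iterate is critical. The polygon $x(\cdot)$ through the iterates satisfies \eqref{eq:H1} with $q=\alpha L$. Hence $\|\nabla f(x)\|\le2\|x'\|$ and $-(f\circ x)'\ge(1-q)\|x'\|^2>0$ almost everywhere.

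Let $X$ be a ball. The uniform Kurdyka-\L{}ojasiewicz inequality \cite[Proposition 5]{Josz} provides a locally integrable function $\chi:\R\to[0,\infty)$ such that $\chi(f(x))\|\nabla f(x)\|\ge1$ for all $x\in X$ outside finitely many level sets of $f$. While the polygon is in $X$, we thus have almost everywhere
\begin{equation*}
\|x'\|\le2\chi(f(x))\|x'\|^2\le-\frac{2}{1-q}\,\chi(f(x))\,(f\circ x)'.
\end{equation*}
Since $f\circ x$ is decreasing and $f(X)$ is bounded, the part of the polygon inside $X$ has finite length. If $\|x_k\|\not\to\infty$, then the polygon returns to some ball at arbitrarily late times. It can travel from that ball to the complement of a larger one only finitely many times. It is therefore bounded, has finite length, and converges. Its limit is critical because $\alpha\nabla f(x_k)\to0$, and the first case of Theorem \ref{thm:main} applies. If $\|x_k\|\to\infty$, then the third case applies with $x^*=0$ to a tail of the sequence.
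\end{proof}

\section{Proof of Theorem \ref{thm:time}}
\label{sec:time}

On $M:=I\times X$, with points $(t,x)$, consider
\begin{equation*}
u:=F(t,x),\qquad\theta:=x,\qquad a:=-\partial_tF,\qquad b:=1,\qquad s:=\|\nabla_xF\|.
\end{equation*}
This is a definable system by the chain rule. Let $\kappa$ be as in Definition \ref{def:system}, let $w,\nu,T$ be given by Proposition \ref{prop:KL}, and set
\begin{equation*}
h_\epsilon(t,u):=\min\left\{\kappa(t,u),\frac{1}{\epsilon\,\nu(t)}\right\}.
\end{equation*}
Let $x(\cdot)$ solve \eqref{eq:time}, with speed $V:=\|x'\|=s/\epsilon$. Then $u'=\partial_tF-sV$, while \eqref{eq:drift} reads $|w-\partial_tF|\le\nu s$. Hence $w-u'\ge s(V-\nu)$ for $t\notin T$. If $V>\nu$, then $s>0$ and $h_\epsilon s=\min\{\kappa s,V/\nu\}\ge1$. If $V\le\nu$, then $h_\epsilon s\le V/\nu\le1$. In both cases,
\begin{equation*}
h_\epsilon\,(w-u')\ge h_\epsilon s\,(V-\nu)\ge V-\nu.
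\end{equation*}
By Proposition \ref{prop:length}, $\int_{t_0}^{t_1}V\,dt\le C+\int_\R\nu\,dt$, where $C$ depends neither on $\epsilon$ nor on the solution. This proves the theorem.

\begin{proof}[Proof of Corollary \ref{cor:time}]
By Theorem \ref{thm:time} and Helly's selection theorem, a subsequence converges pointwise to a function $x(\cdot)$ of bounded variation with values in $X$. Since $\int_{t_0}^{t_1}\|\nabla_xF(t,x_j(t))\|\,dt\le c\,\epsilon_j$, Fatou's lemma gives $\nabla_xF(t,x(t))=0$ almost everywhere. This equality extends to every continuity point of $x(\cdot)$, and the other points form a countable set.
\end{proof}

The last example shows that definability in time cannot be replaced by monotone dependence on a parameter. In particular, Theorem \ref{thm:time} does not follow from length bounds for frozen parameters.

\begin{example}
For $\lambda\in(0,1]$, let
\begin{equation*}
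F_\lambda(x_1,x_2):=\big(\lambda^2x_1-(x_2-\lambda)(2\lambda-x_2)\big)^2+\lambda^4(x_2-\lambda)^2.
\end{equation*}
Its sublevel sets are compact and its only critical point is $(0,\lambda)$, to which all its gradient trajectories converge. Since $F_\lambda(0,2\lambda)=\lambda^6$, a trajectory starting close enough to $(0,2\lambda)$ stays in $\{F_\lambda\le4\lambda^6\}$. This set lies in a ball independent of $\lambda$, and meets the line $x_2=3\lambda/2$ only where $|x_1-1/4|\le2\lambda$. Now let $\lambda(t)$ take the values $1,1/2,1/4,\dots$ in turn, each for a sufficiently long time. The solution of $x'=-\nabla F_{\lambda(t)}(x)$ starting at $(0,2)$ is bounded, and both $(0,0)$ and $(1/4,0)$ are among its cluster points.
\end{example}

\end{document}
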